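\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\O{{\mathcal O}}
\def\cst{{\rm const}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\def\rem{\refstepcounter{theorem}\paragraph{Remark \thetheorem}}
\def\proof{\paragraph{Proof}}
\def\qed{\hfill$\square$\medskip}
\def\head#1{\begin{center}\textbf{#1}\end{center}}

\begin{document}

\title{Triviality of principal bundles on covering families of curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the principal bundles on a smooth projective variety in
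characteristic $p$ whose associated vector bundles are all semistable.
If the variety has Picard number one and trivial Nori fundamental group,
these are exactly the bundles that are trivial on a covering family of
curves. Nothing is assumed about the Chern classes or about the
algebraically closed ground field. On an arbitrary smooth projective
variety, a bundle with full almost simple holonomy is numerically flat or
trivial on such a family. We deduce a restriction theorem for strong
semistability with respect to any rational class in the interior of the
movable cone, and an analogue of Grothendieck's splitting theorem.
\bigskip

{\it Mathematics subject classification 14J60, 14G17, 14L24}
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $G$ a
semisimple group over $k$. Let $X$ be a smooth projective variety of
dimension $n\ge2$ with a very ample divisor $H$. An open subset is called
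big if its complement has codimension at least two, and a rational
$G$-bundle is a principal $G$-bundle $E$ on a big open subset of $X$.

If $E$ is semistable, the vector bundle $E(V)$ attached to a representation
$V$ can be unstable, by an amount which was bounded by Coiai and Holla
\cite{CH} and by Langer \cite{L1}. By Ramanan and Ramanathan \cite{RR}, all
the $E(V)$ are semistable exactly when $E$ is strongly semistable, that is,
when all its Frobenius pull-backs are semistable. There is one evident
geometric reason for this to happen: $E$ may be trivial on curves which
sweep out $X$. In this paper we show that, apart from the contributions of
flat bundles and of line bundles, there is no other reason.

A family of curves in an open set $U\subset X$ is a smooth projective
morphism of varieties ${\cal C}\to T$ with connected one-dimensional fibres,
together with a morphism ${\cal C}\to U$ which is non-constant on the fibres.
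It is \textbf{$m$-connecting} if the $m$-fold fibre product of ${\cal C}$
over $T$ dominates $X^m$, and \textbf{covering} if this holds for $m=1$.

\begin{theorem}\label{main}
Assume that $X$ has Picard number one and that every numerically flat vector
bundle on $X$ is trivial. For a rational $G$-bundle $E$ the following are
equivalent.
\begin{enumerate}
\item $E$ is strongly semistable.
\item There is a big open set $U$, every finite subset of which lies in the
image of a non-constant morphism $f:C\to U$ from a smooth projective curve
with $f^*E$ trivial.
\item For every $m$, the bundle $E$ is trivial on all members of some
$m$-connecting family of curves.
\item $E$ is trivial on all members of some covering family of curves.
\end{enumerate}
\end{theorem}

By Esnault and Mehta \cite{EM}, the second hypothesis holds when Nori's
fundamental group scheme is trivial, for instance when $X$ is simply
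connected and $H^0(X,\Omega^1_X)=0$. So the theorem applies to all smooth
complete intersections of dimension at least three, and to K3 surfaces of
Picard number one. It implies that every vector bundle on such a variety
splits into line bundles on a covering family (Corollary \ref{split}).
Neither hypothesis can be omitted (Remark \ref{sharp}).

On an arbitrary $X$ we replace $H^{n-1}$ by any rational curve class $\alpha$
which is positive on all non-zero pseudoeffective divisor classes. A curve
$f:C\to X$ is \textbf{of class $\alpha$} if $f_*[C]$ is a positive multiple
of $\alpha$. We say that $E$ has full holonomy if the only saturated rank
one subsheaves of non-negative $\alpha$-degree in the bundles $E(V)$ are
those given by $G$-stable lines.

\begin{theorem}\label{hol}
Let $G$ be almost simple and let $E$ have full holonomy. Then either
${\rm ad}(E)$ extends to a numerically flat bundle on $X$, or for every $m$
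the bundle $E$ is trivial on an $m$-connecting family of curves of class
$\alpha$. In the second case the total space of $E$ is swept out by complete
curves.
\end{theorem}

\begin{theorem}\label{restr}
Let $E$ be a rational $G$-bundle such that all the $E(V)$ are
$\alpha$-semistable. For every $m$ there is an $m$-connecting family of
curves of class $\alpha$ on every member of which $E$ is strongly semistable.
\end{theorem}

The proof goes as follows. Let $N$ be a maximal unipotent subgroup of $G$.
It is enough to find complete curves in the open variety $W=E/N$. In Section
3 we show that, in the absence of flat factors, $\alpha$ bounds the degree of
every divisor on $W$. Here we use holonomy to control a base locus, as
H\"oring and Peternell \cite{HP} and Langer \cite{L4} do over the complex
numbers, and we use invariant theory in the manner of \cite{RR}.

In Section 4 we deduce that the required curve class is given by a nef and
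big divisor on a surface in a compactification of $W$. This divisor has
degree zero on the boundary. By Keel's theorem \cite{Ke} it yields complete
curves in $W$ if it is torsion on the boundary, but there is no reason for
this when $k\ne\overline{\mathbb F}_p$. The main point, in Section 5, is to
remove this obstruction. We force the surface to contain auxiliary curves
whose points at infinity generate the Jacobian of the boundary. In Section 6
we show that such curves exist because $G$ is semisimple.

We now recall earlier work. On a curve over $\overline{\mathbb F}_p$, a
strongly semistable vector bundle of degree zero becomes trivial on a finite
cover, by Lange and Stuhler \cite{LS}. This fails over larger fields, and in
higher dimension triviality on a finite cover forces the Chern classes to
vanish numerically. The theorem of Mehta and Ramanathan \cite{MR} treats only
one Frobenius pull-back at a time. Brenner \cite{Br} showed that there is no
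restriction theorem of Bogomolov type for strong semistability, and Langer
\cite{L2} proved one for very general hypersurfaces under a condition on the
cotangent bundle. For movable classes even ordinary semistability need not be
preserved on a given covering family (\cite[\S7]{BDPP}; see \cite{RT} for a
positive result).

Our curves may have singular images, and we have no bound for their degree.
The method does not apply in characteristic zero.

\section{Definitions and preliminary results}

Algebraic groups are smooth and affine. We write $F$ for the Frobenius
morphism and $q=p^e$. Fix a norm on $N^1(X)_\R$. The assumption on $\alpha$
means that
\begin{equation}\label{norm}
\|L\|\le\cst\cdot(\alpha\cdot L)\quad\mbox{for all pseudoeffective }L.
\end{equation}
The degree of a divisor on a quasi-projective variety is the degree of its
closure in a fixed projective embedding. If $Y_1\dashrightarrow Y_2$ is
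dominant and generically finite, all but finitely many prime divisors
$Z_2\subset Y_2$ are images of prime divisors $Z_1\subset Y_1$ with
\begin{equation}\label{compare}
\deg Z_2\le\cst\cdot\deg Z_1 .
\end{equation}
Indeed, on a common projective model a multiple of the first hyperplane class
exceeds the second by an effective divisor.

\head{Semistability and holonomy}

\begin{definition}
Let $G$ be any connected algebraic group. A rational $G$-bundle $E$ is
\textbf{absolutely semistable} if every $E(V)$ is $\alpha$-semistable of
degree zero. It has \textbf{full holonomy} if moreover every non-zero section
of $E(V)\otimes L$, with $L$ a line bundle and $\alpha\cdot L=0$, lies in
$E(\ell)\otimes L$ for a $G$-stable line $\ell\subset V$.
\end{definition}

Taking exterior powers and duals, one sees that $E$ is absolutely semistable
if and only if $H^0(E(V)\otimes L)=0$ for all $V$ and all $L$ with
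$\alpha\cdot L<0$. For $G$ semisimple and $\alpha=H^{n-1}$ this is strong
semistability (\cite[Theorem 3.23]{RR}, \cite[Corollary 2.8]{L1}; see
\cite{JLR} for movable classes). The property is preserved by a finite
surjection $X'\to X$ of smooth varieties, with $\alpha$ pulled back, since
the norm of a non-zero section of $E(V)\otimes L'$ is a non-zero section of
some $E(\Sym^jV)\otimes{\rm Nm}(L')$.

The following is a form of the holonomy reduction of \cite{BK} and \cite{BP}.

\begin{proposition}\label{reduction}
Let $E$ be absolutely semistable. After pull-back by a composite of Frobenius
morphisms and finite \'etale covers, $E$ has a rational reduction to a
connected subgroup which has full holonomy.
\end{proposition}
\proof
Among all absolutely semistable reductions to connected subgroups on such
covers, take one whose group has least dimension, and call it $(G,E)$ again.
Let $s\ne0$ be a section of $E(V)\otimes L$ with $\alpha\cdot L=0$. It vanishes
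on no divisor, so over a big open set $U$ it gives an equivariant map
$\varphi$ from $E$ to the space of lines in $V$. Let $\Omega$ be the closure
of the image.

If $\Omega'\subsetneq\Omega$ is closed and $G$-stable, then
$\varphi^{-1}(\Omega')$ contains no divisor. For let $I$ be the module of
forms of large degree $j$ vanishing on $\Omega'$. The map $E(I)\to L^j$ is
non-zero, so it vanishes on no divisor. In particular $\Omega$ has no
non-constant invariant rational function, and by Rosenlicht's theorem it has
a dense orbit. After removing a further subset of codimension two from $U$,
the map $\varphi$ takes values in this orbit $G/G_1$.

Let $G_2$ be the reduced identity component of the group scheme $G_1$. The
reduction to $G_1$ lifts to a reduction $E_2$ to $G_2$ after a Frobenius
pull-back and an \'etale cover of $U$. The cover extends to $X$ by purity.
The bundle $\O(1)$ is ample on $G/G_2$. So for every character $\chi$ of $G_2$,
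some $E_2(\chi)\otimes L^j$ is a quotient of a bundle $E(V')$. Thus all the
$E_2(\chi)$ have degree $\ge0$, and hence degree $0$. Every representation of
$G_2$ is a subquotient of a representation of $G$, so $E_2$ is absolutely
semistable. By minimality $G_2=G$, and $\Omega$ is a point. \qed

\head{Sections of Frobenius pull-backs}

The next lemma is a variant of the global generation theorem for test ideals
(compare \cite{Mu}).

\begin{lemma}\label{root}
On every smooth quasi-projective variety $Y$ there is a line bundle ${\cal N}$
with the following property. Let ${\cal E}$ be a vector bundle, and let
${\cal G}\otimes{\cal N}$ be the subsheaf of ${\cal E}\otimes{\cal N}$ generated
by its global sections. For $e$ large, depending only on $Y$, every global
section of $F^{e*}{\cal E}$ lies in $F^{e*}{\cal G}$. One may tensor ${\cal N}$
by any globally generated line bundle.
\end{lemma}
\proof
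Put ${\cal N}=\omega_Y(\dim Y+1)$. Extend $\omega_Y$ to a coherent sheaf
$\omega$ on the projective closure. For large $e$ the sheaf
$(F^e_*\omega)(\dim Y+1)$ is $0$-regular by Serre vanishing. So
$(F^e_*\O_Y)^\vee\otimes{\cal N}=(F^e_*\omega_Y)(\dim Y+1)$ is globally
generated. A section of $F^{e*}{\cal E}$ is the same as a map
$(F^e_*\O_Y)^\vee\to{\cal E}$, and the image of such a map therefore lies in
${\cal G}$. \qed

\begin{lemma}\label{flat}
Let ${\cal V}$ be a vector bundle of rank $r$ with trivial determinant on a big
open set $U\subset X$. Suppose that for every $\epsilon>0$ there are $m>0$ and
$L$ with $\alpha\cdot L\le\epsilon m$ such that the sections of
$\Sym^m{\cal V}\otimes L$ have no common zero on the generic fibre of
${\rm Proj}\,\Sym{\cal V}$. Then ${\cal V}$ extends to a numerically flat
bundle on $X$.
\end{lemma}
\proof
The algebra $\Sym{\cal V}_{k(X)}$ is finite over the subalgebra generated by
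these sections. So there is a line bundle $L'$ such that
$\Sym^j{\cal V}\otimes L^{\lfloor j/m\rfloor}\otimes L'$ is generically generated
by global sections for all $j$. The Cartier operator along the fibres is a
surjection $\Sym^{q(r+1)-r}{\cal V}\to F^{e*}{\cal V}$. Hence for large $e$ there
is an injection
$$\O^r\longrightarrow F^{e*}{\cal V}\otimes L_e,\qquad
\alpha\cdot L_e\le(r+2)\epsilon q .$$
Its determinant is an effective divisor in $|rL_e|$. By (\ref{norm}), both
$\|L_e\|$ and the multiplicities of this divisor are at most
$\cst\cdot\epsilon q$.

Fix $e_0$, write $e=e_0+e_1$, and take $\epsilon$ small in terms of $e_0$.
For large $e_1$ the multiplicities are less than $p^{e_1}$, and
$p^{e_1}H-L_e$ is globally generated by Fujita vanishing. So the global
sections of $F^{e_1*}((F^{e_0*}{\cal V})(H))$ generate a subsheaf of colength
less than $p^{e_1}$ at every point of codimension one. By Lemma \ref{root}
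there is a fixed line bundle ${\cal N}'$ such that
$F^{e_0*}{\cal V}\otimes{\cal N}'$ is globally generated in codimension one for
every $e_0$.

It follows that the reflexive extension of ${\cal V}$ is strongly
$H$-semistable. Moreover $r+1$ general sections generate in codimension one,
so the dual of $F^{e_0*}{\cal V}\otimes{\cal N}'$ is the kernel of a map
$\O_X^{r+1}\to({\cal N}')^{r}$. These kernels form a bounded family. Thus
$p^{2e_0}{\rm ch}_2({\cal V})H^{n-2}$ is bounded, and so it is zero. A strongly
semistable reflexive sheaf with
${\rm ch}_1\cdot H^{n-1}={\rm ch}_2\cdot H^{n-2}=0$ is a numerically flat
bundle \cite[Theorem 4.1 and Proposition 5.1]{L3}. \qed

\section{Invariant theory and sections of associated bundles}

In this section $G$ is semisimple of adjoint type, $B=TN$ is a Borel subgroup
and $E$ is a $G$-bundle on a big open set $U$. We put $\Phi=E/B$ and $W=E/N$,
with projection $\pi:\Phi\to U$. A character $\mu$ of $T$ gives line bundles
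$L_\mu$ on $G/B$ and on $\Phi$. Signs are chosen so that
$V_\mu=H^0(G/B,L_\mu)$ is non-zero for dominant $\mu$. Let $|\mu|$ be an
integral linear form which is positive on the non-zero elements of the
dominant cone. For a line bundle $L$ on $X$ we have
$$H^0(W,L)=\bigoplus_\mu H^0(\Phi,L_\mu\otimes L)
=\bigoplus_\mu H^0(U,E(V_\mu)\otimes L).$$
A simple factor of $G$ is called \textbf{flat} if $E(V)$ extends to a
numerically flat bundle for every representation $V$ of that factor. The aim
of this section is the following result.

\begin{proposition}\label{gap}
Assume that $E$ has full holonomy and that no simple factor of $G$ is flat.
Then there is $c>0$ such that
\begin{equation}\label{gapeq}
H^0(U,E(V_\mu)\otimes L)\ne0\quad\Longrightarrow\quad\alpha\cdot L\ge c\,|\mu| .
\end{equation}
\end{proposition}

We need two lemmas.

\begin{lemma}\label{size}
Let $f\ne0$ be an element of $H^0(W,L)$ whose components all have $|\mu|\le m$.
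Then $\|L\|$ and $\deg({\rm div}f)$ are at most
$\cst\cdot(m+|\alpha\cdot L|)$.
\end{lemma}
\proof
Trivialize $E$ at the generic point of a finite normal cover $X'\to X$, and
let $Q$ be a normal projective compactification of $G/N$. The algebra
$k[G/N]=\bigoplus V_\mu$ is finitely generated. So there are effective Cartier
divisors $D_0$ on $X'$ and $Q_0$ on $Q$ with
$E(V_\mu)\subset V_\mu\otimes\O(|\mu|D_0)$ and $V_\mu\subset H^0(Q,|\mu|Q_0)$
for all $\mu$. Then $f$ gives a non-zero section of
$(L+mD_0)\boxtimes mQ_0$ on $X'\times Q$. In particular $L+\cst\cdot mH$ is
pseudoeffective, and (\ref{norm}) bounds $\|L\|$. Now (\ref{compare}), for
$X'\times Q\dashrightarrow W$, bounds the part of ${\rm div}f$ outside a fixed
finite set of prime divisors. The multiplicity along each of these is also at
most $\cst\cdot(m+\|L\|)$, as one sees by intersecting with an ample class on
a fixed blow-up of $X'\times Q$ on which they appear. \qed

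Let $Z\subset\Phi$ be an integral closed subscheme of dimension $n+j$, with
$j\ge0$. Using $A_{n-1}(U)=\Pic X$, define
$$h(Z;\mu_0,\dots,\mu_j)=\alpha\cdot
\pi_*\big(c_1(L_{\mu_0})\cdots c_1(L_{\mu_j})\cap[Z]\big).$$
Fix $\lambda$ with $L_\lambda$ very ample on $G/B$. Put
$h(Z)=h(Z;\lambda,\dots,\lambda)$, and let $d(Z)$ be the $L_\lambda$-degree of
the generic fibre of $Z\to U$, which is $0$ if that fibre is empty.

\begin{lemma}\label{height}
Assume that $E$ has full holonomy. Then $h(Z;\mu_0,\dots,\mu_j)\ge0$ for
dominant $\mu_i$. If $Z$ dominates $U$, then $h(Z)=0$ if and only if $Z=\Phi$.
\end{lemma}
\proof
The first claim is clear if $Z$ does not dominate $U$. Otherwise we may assume
by continuity that the $L_{\mu_i}$ are very ample on $G/B$. In the product of
the bundles of lines in the $E(V_{\mu_i})$, consider the hypersurface of those
$(s_0,\dots,s_j)$ which have a common zero on $Z$. A multiple of it is the
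push-forward of the incidence cycle. Computing its class, we find that it is
defined by a section, the Chow form, of
$E(\bigotimes_i\Sym^{d_i}V_{\mu_i}^*)\otimes L$ with
$\alpha\cdot L=h(Z;\mu_0,\dots,\mu_j)$. So this number is $\ge0$.

If it is zero, the Chow form spans a $G$-stable line. Since it determines the
geometric generic fibre of $Z$, this fibre is stable under $G$, and $Z=\Phi$.
Conversely the Chow form of $G/B$ is $G$-invariant, so $h(\Phi)=0$. \qed

\head{Proof of Proposition \ref{gap}}

Suppose that there are non-zero sections of $L_{\mu_j}\otimes L_j$ with
$\mu_j\ne0$ and $\alpha\cdot L_j/|\mu_j|\to0$. By Lemma \ref{size} we may
assume that the classes $(\mu_j,L_j)/|\mu_j|$ converge in
${\cal X}^*(T)_\R\oplus N^1(X)_\R$ to $(\mu_\infty,L_\infty)$. Here
$|\mu_\infty|=1$ and $\alpha\cdot L_\infty=0$.

For a fixed large $a$, let ${\cal A}$ be the open convex cone of classes
$(\mu,L)$ with $\mu$ regular dominant and $L-a|\mu|H$ ample. Every
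$\Q$-line bundle on $\Phi$ with class in ${\cal A}$ is semiample. Choose
$\Q$-line bundles $M_i$ whose classes tend to $(\mu_\infty,L_\infty)$ and
satisfy $M_i-M_{i+1}\in{\cal A}$. They are $\Q$-effective, and the
$\alpha$-degrees $\epsilon_i\ge0$ of their second components tend to $0$. Let
${\cal B}_i$ be the intersection of the stable base locus of $M_i$ with the
generic fibre of $\pi$. These sets increase with $i$.

\medskip\noindent\emph{Step 1: all the ${\cal B}_i$ are empty.} The argument
is modelled on Faltings' product theorem \cite{Fa}. If the claim fails, we may
drop some terms and assume that all the ${\cal B}_i$ are non-empty of the same
dimension. Let $Z_0\ne\Phi$ be the closure of a component of ${\cal B}_1$ of
this dimension.

Take ${\cal N}$ on $\Phi$ as in Lemma \ref{root}. Take $m$ such that $mM_2$ is
integral and effective and $m(M_1-M_2)-{\cal N}\in{\cal A}$. All sections of
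$mM_2+{\cal N}$ vanish on $Z_0$. So all sections of $qmM_2$ vanish to order at
least $q$ along $Z_0$, for large $q$. Letting $q\to\infty$, we get
$\mult_{Z_0}\Delta\ge1/m$ for every effective $\Q$-divisor
$\Delta\sim_\Q M_2$. The same then holds for $M_i$ with $i\ge2$, because
$M_2-M_i$ is semiample.

Fix $i\ge2$ and put $\theta=h+\epsilon_i d$. If $Z\supsetneq Z_0$ is integral,
its generic fibre is not contained in ${\cal B}_i$. So some effective
$\Delta\sim_\Q M_i$ does not contain $Z$. Choose $a'$, independent of $i$, such
that $a'\lambda$ minus the weight of $M_i$ is dominant. Lemma \ref{height}
gives $h(Z\cdot\Delta)\le a'h(Z)+\epsilon_id(Z)$, and we have
$d(Z\cdot\Delta)\le a'd(Z)$. Thus
$$\theta(Z\cdot\Delta)\le(a'+1)\,\theta(Z),\qquad
\mult_{Z_0}(Z\cdot\Delta)\ge\frac1m\mult_{Z_0}Z .$$
Hence some component of $Z\cdot\Delta$ contains $Z_0$ and has ratio
$\theta/\mult_{Z_0}$ at most $m(a'+1)$ times that of $Z$. Starting from $\Phi$
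and repeating until we reach $Z_0$, we obtain
$h(Z_0)\le\cst\cdot\epsilon_i$. So $h(Z_0)=0$, contrary to Lemma \ref{height}.

\medskip\noindent\emph{Step 2: a simple factor is flat.} Let $G_1$ be a simple
factor on which $\mu_\infty$ is non-zero, and let $V$ be a representation of
$G_1$. Let $\epsilon>0$. By Step 1 there are $\mu$ and $L$, with $|\mu|$ large,
$\mu/|\mu|$ close to $\mu_\infty$ and $\alpha\cdot L\le\epsilon|\mu|$, and a
tuple $s$ of sections of $L_\mu\otimes L$ without common zero on the generic
fibre. Trivialize $E$ and $L$ over $\overline{k(X)}$, so that
$s\in V_\mu^{\oplus t}\otimes\overline{k(X)}$.

Let $\tau$ be a one-parameter subgroup over $\overline{k(X)}$, with component
$\tau_1$ in $G_1$. Evaluate $s$ at the fixed points in $G/B$ of a maximal torus
containing $\tau$. This shows that $s$ has a non-zero component in every
extremal weight space. So the lowest $\tau$-weight of $s$ is at most
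$-c_1|\mu|\,\|\tau_1\|$, where $c_1>0$ depends only on $\mu_\infty$.
Put $m=\lfloor c_2|\mu|\rfloor$, with $c_2>0$ small in terms of $c_1$ and $V$.
By the Hilbert--Mumford criterion, $s\otimes v^{\otimes m}$ is semistable for
every non-zero $v\in V^*\otimes\overline{k(X)}$. Hence some homogeneous
invariant polynomial defined over $k$, of degree $j>0$, does not vanish on it.

This polynomial is an equivariant map $V_\mu^{\oplus t}\to\Sym^{jm}V$ of degree
$j$. It sends $s$ to a section of $\Sym^{jm}E(V)\otimes L^j$ which does not
vanish at $v$. Finitely many such sections, which we may take with a common
$j$, have no common zero. Since $\alpha\cdot L^j\le\cst\cdot\epsilon jm$, Lemma
\ref{flat} shows that $E(V)$ is numerically flat. So $G_1$ is flat, which is a
contradiction. \qed

Since $W\to\Phi$ is the $T$-bundle associated with the $L_\mu$, pull-back
identifies $\Pic(X)_\Q$ with $\Pic(W)_\Q$. So $\alpha$ defines a homomorphism
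$\gamma:\Pic W\to\Q$.

\begin{corollary}\label{polar}
If (\ref{gapeq}) holds, there is $c'>0$ with $\gamma(Z)\ge c'\deg Z$ for every
prime divisor $Z\subset W$.
\end{corollary}
\proof
A multiple of $Z$ is the divisor of some $f\in H^0(W,L)$. Apply Lemma
\ref{size} with $m=\lfloor\alpha\cdot L/c\rfloor$. \qed

\section{A result on movable curve classes}

Let $Y_0$ be a normal projective variety of dimension $d\ge2$. Let
$\gamma:{\rm Cl}(Y_0)\to\Q$ be a homomorphism which is $\ge0$ on prime divisors,
and assume that for some $c>0$
\begin{equation}\label{uniform}
\gamma(Z)\ge c\deg Z\quad\mbox{for all but finitely many prime divisors }Z.
\end{equation}
A model is a normal projective variety with a birational morphism to $Y_0$. We
extend $\gamma$ to models by push-forward, and (\ref{uniform}) persists by
(\ref{compare}). Since $\gamma\ge0$ on ample divisors, it vanishes on
numerically trivial ones.

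\begin{proposition}\label{lefschetz}
There are a $\Q$-factorial model $Y$, an ample divisor $A$ and a big
$\Q$-divisor $M$ on $Y$ such that $\gamma(Z)=M\cdot A^{d-2}\cdot Z$ for every
prime divisor $Z\subset Y$.
\end{proposition}

\head{Models and volumes}

By de Jong \cite[5.13, 5.15]{dJ} there is a smooth projective alteration
$\tilde Y\to Y_0$, invariant under a finite group $\Lambda$, such that
$k(\tilde Y)^\Lambda$ is purely inseparable over $k(Y_0)$. Intersecting the
structure sheaf of $\tilde Y/\Lambda$ with $k(Y_0)$ gives a model $Y$ and a
finite map $\tilde Y\to Y$. Invariant $\Q$-Cartier divisors descend to $Y$ by
the norm, and $Y$ is $\Q$-factorial. So every model is dominated by a
$\Q$-factorial one.

We use Fujita approximation \cite{Ta} and the fact that the volume is
continuously differentiable on the big cone \cite{Cu}. Write $d\cdot m_D$ for
its derivative at $D$, so that $m_D(D)=\vol D$.

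\begin{lemma}\label{restricted}
Let $Y$ be $\Q$-factorial, $Z$ a prime divisor, $D$ a big class and $D'$ a
$\Q$-divisor with $D'-D$ ample. For $jD'$ Cartier, let $r_j$ be the rank of
$H^0(Y,jD')\to H^0(Z,jD')$. Then
$m_D(Z)\le\liminf(d-1)!\,r_j/j^{d-1}$. In particular
$m_D(Z)\le\vol(D|_Z)$.
\end{lemma}
\proof
Let $D''$ be a $\Q$-divisor close to $D$ and $t>0$ a small rational number.
For large $j$ and $0\le i\le tj$, the sheaf
$\O(jD'-\lfloor jD''\rfloor+iZ)$ is globally generated. Multiplying by a
section which does not vanish on $Z$, we see that each of the first $tj$ steps
of the filtration of $H^0(\lfloor jD''\rfloor)$ by order along $Z$ has dimension
at most $r_j$. So
$$\vol D''-\vol(D''-tZ)\le t\,\liminf d!\,r_j/j^{d-1}.$$
Let $D''\to D$ and $t\to0$. For the last claim let $D'\to D$. \qed

The next lemma starts from the variational method of Lehmann and Xiao
\cite{LX}. We need to approximate $\gamma$ from above.

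\begin{lemma}\label{above}
For every $\epsilon>0$ there are a $\Q$-factorial model and an ample
$\Q$-divisor $A$ on it such that $\gamma(A)\ge(1-\epsilon)A^d$ and
$\gamma(Z)\le A^{d-1}\cdot Z$ for every prime divisor $Z$.
\end{lemma}
\proof
Take $\tilde Y\to Y$ as above. Let ${\cal K}\subset N^1(Y)_\R$ be the closed
cone spanned by the prime divisors satisfying the inequality in
(\ref{uniform}). Its slice $\gamma=1$ is compact. Subtracting from a big
$\Q$-divisor its asymptotic fixed multiplicities along the finitely many other
prime divisors gives a class in ${\cal K}$. This preserves the volume and does
not increase $\gamma$. Hence $\vol/\gamma^d$ attains its maximum on the big
cone, at some $L$. Scale $L$ so that $\vol L=\gamma(L)=v$. Then $m_L=\gamma$,
and $\vol D\ge v$ implies $\gamma(D)\ge v$.

Let $L'$ be a $\Q$-divisor close to $L$ with $L'-L$ ample. Let ${\cal N}$ be a
very ample divisor on $Y$ whose pull-back to $\tilde Y$ is as in Lemma
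\ref{root}. For large and divisible $m$, take the normalized blow-up of the base
ideal of $mL'+{\cal N}$ on $\tilde Y$. It is $\Lambda$-equivariant, so it
descends to a model $\nu:Y_1\to Y$, and the fixed part descends to an effective
$\Q$-Cartier divisor $\Delta$. Then
$$A=\frac1m\big(\nu^*(mL'+{\cal N})-\Delta\big)$$
is nef. By Lemma \ref{root}, every section of $qmL'$ vanishes along $q\Delta$
for large $q$. Multiplication by a general section of $q{\cal N}$ therefore
embeds $H^0(Y,qmL')$ in $H^0(Y_1,\lfloor qmA\rfloor)$.

Lemma \ref{restricted} now gives $\gamma(Z)\le A^{d-1}\cdot Z$ when $Z$ is the
strict transform of a prime divisor of $Y$. For exceptional $Z$ this is
trivial. We also get $\vol(\nu_*A)\ge A^d\ge\vol L'\ge v$, so $\gamma(A)\ge v$.
On the other hand $A^d\le\vol(L'+{\cal N}/m)$, which is close to $v$. It remains
to pull $A$ back to a $\Q$-factorial model and add a small ample class. \qed

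\head{An estimate for the Lefschetz operator}

Let $Y$ be $\Q$-factorial and $A$ ample. For linear forms on $N^1(Y)_\R$ we
write $\beta\le\beta'$ if the inequality holds on all prime divisors. The
following lemma is a numerical analogue of the uniform estimates for the
Laplacian in \cite{GPS}.

\begin{lemma}\label{laplace}
For $b\ge1$ there is $\eta=\eta(d,b)\in(0,1)$, independent of $Y$ and $A$, with
the following property. If $u\in N^1(Y)_\R$ satisfies
$$uA^{d-2}\le\eta A^{d-1},\qquad uA^{d-1}\ge-\eta A^d,\qquad
bA-u\mbox{ is pseudoeffective},$$
then $A+u$ is big.
\end{lemma}
\proof
Scale $A$ and $u$ so that $A^d=1$, and put $f(t)=\vol(A+tu)$. Suppose that $f$
has a first zero $t_0\le1$. For $0\le t<t_0$ put $m_t=m_{A+tu}$. If $Z$ is prime
and $m_t(Z)>0$, then Lemma \ref{restricted}, Fujita approximation and the
Khovanskii--Teissier inequality on $Z$ give
$$m_t(Z)\le\frac{\big((A+tu)A^{d-2}Z\big)^{d-1}}{(A^{d-1}Z)^{d-2}}
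\le\kappa\,A^{d-1}Z,\qquad\kappa=(1+\eta)^{d-1}.$$
So $\kappa A^{d-1}-m_t\ge0$. Evaluating on $A+tu$ shows that
$g(t)=(1+\eta)^d-f(t)$ is $\ge0$. Evaluating on $bA-u$ gives
$$-m_t(u)\le b\,(\kappa-m_t(A))+\kappa\eta .$$
If $m_t(u)\le0$, then $m_t(A)=f(t)-t\,m_t(u)\ge f(t)$, and so
$-m_t(u)\le b\,g(t)$. This also holds if $m_t(u)>0$. Thus $g'\le db\,g$, and
$$1\le g(t_0)\le\exp(db)\,\big((1+\eta)^d-1\big).$$
This is false for small $\eta$. \qed

\paragraph{Proof of Proposition \ref{lefschetz}}
Put $b=1/\eta(d,1)$ and take $(Y,A)$ as in Lemma \ref{above} with
$\epsilon=\eta(d,b)$. Then $\beta=A^{d-1}-\gamma$ satisfies
$0\le\beta\le A^{d-1}$ and $\beta(A)\le\epsilon A^d$. By the Hodge index theorem
there is a rational class $u$ with $uA^{d-2}=-\beta$.

Let $t\ge0$ be least such that both $tA+u$ and $tA-u$ are pseudoeffective. If
$t\ge b$, Lemma \ref{laplace} with constant $1$ applies to $\pm u/t$. Then both
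classes are big, contrary to the choice of $t$. So $t<b$, and Lemma
\ref{laplace} with constant $b$ shows that $M=A+u$ is big. We have
$MA^{d-2}=\gamma$, and we may rescale $A$ and $M$ to make $A$ Cartier. \qed

\section{Construction of complete curves}

Let $Y$, $A$, $M$ and $\gamma$ be as in Proposition \ref{lefschetz}, with
$d\ge3$. Write
$$M\sim_\Q A'+\sum b_jZ_j$$
with $A'$ ample, $b_j>0$ and $Z_j$ prime. The prime divisors on which $\gamma$
vanishes are among the $Z_j$. Order them as $R_1,\dots,R_s$, and let $R$ be
their union.

An integral curve $D\not\subset R$ is of \textbf{type $a$} if
\begin{enumerate}
\item $D$ meets $R_1\cup\dots\cup R_a$ in a single point, its \textbf{initial
point}, which lies on $R_a$;
\item $Y$, $R$ and $D$ are smooth at all points of $D\cap R$;
\item either $D$ is transversal to $R$, or $D\cap R$ is a single point.
\end{enumerate}
We say that $R_a$ is \textbf{accessible} if it has a dense open subset
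$R_a^\circ$ such that the following holds over every algebraically closed
extension of $k$. For each integral curve $\Gamma\subset R_a$ meeting
$R_a^\circ$, there is an irreducible family of curves of type $a$ whose initial
points form a dense subset of $\Gamma$, and no point of $R$ lies on all its
members.

\begin{theorem}\label{curves}
If $R_1,\dots,R_s$ are accessible, then $Y\setminus R$ contains a complete
integral curve whose class is a positive multiple of $\gamma$.
\end{theorem}
\proof
Put $l=d-2$. In Steps 1 to 4 we work with generic parameters, over an extension
of $k$. In Step 5 we specialize them.

\medskip\noindent\emph{Step 1: the boundary curve and the auxiliary curves.}
For $a=1,\dots,s$ we construct sections $f_{a,1},\dots,f_{a,l}$ of a multiple
of $A$, an integral curve $\Gamma_a\subset R_a$, and finitely many curves of
type $a$. The points at which these last curves meet $R$ are called special.

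Suppose that this has been done for the indices less than $a$. For large $q$,
choose the $f_{a,i}$ general among the sections which agree with
$f_{a-1,i}^{\,q}$ on $R_1\cup\dots\cup R_{a-1}$ and vanish at the special points
already lying on $R_a$. (For $a=1$ take general sections of a very ample
multiple of $A$.) By induction, their common zeros on
$R_a\cap(R_1\cup\dots\cup R_{a-1})$ are finite in number. By Serre vanishing and
Bertini's theorem, they cut out on $R_a$ an irreducible curve $\Gamma_a$,
transversally at its general point and at those special points. Moreover
$\Gamma_a$ meets $R_a^\circ$ and lies in no $Z_j$ other than $R_a$.

Let $\Gamma_{\le a}=\Gamma_1\cup\dots\cup\Gamma_a$ with its reduced structure,
and let $g>\dim\Pic\Gamma_{\le a}$. Take the family which accessibility provides
for $\Gamma_a$. After enlarging the field, let
$D^\pm_{a,1},\dots,D^\pm_{a,g}$ be $2g$ independent generic members, with
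initial points $x_{a,j}^\pm$. This completes the induction.

Put $\Gamma=\Gamma_{\le s}$ and $\sigma_i=f_{s,i}$. The common zero set of the
$\sigma_i$ on $R$ is $\Gamma$. No auxiliary curve lies in a $Z_j$, and each
special point $P$ lies on exactly one auxiliary curve $D$. At $P$ there are
local coordinates $b,x,y_1,\dots,y_l$ such that $R=\{b=0\}$, the function $x$ is
a parameter on $D$, and
$$\sigma_i\equiv y_i^{\,q_P}\pmod b$$
for a power $q_P$ of $p$. After raising the $\sigma_i$ to a power of $p$, we may
assume that $q_P$ is at least the order of contact $\kappa$ of $D$ and $R$ at
$P$.

\medskip\noindent\emph{Step 2: a surface through the auxiliary curves.} The
ideal of $D$ at $P$ is generated by $b-wx^\kappa$ and the $y_i-v_ix$, for
suitable functions $v_i$ and a unit $w$. Put $q_0=1$ if $\kappa=1$, and
$q_0=q_P$ otherwise. Define
$$z_0=b-wx^\kappa,\qquad
z_i=y_i^{q_0}-w^{-1}v_i^{q_0}x^{q_0-\kappa}\,b\quad(1\le i\le l).$$
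Then $z_i\equiv(y_i-v_ix)^{q_0}$ modulo $z_0$. So $J_P=(z_0,\dots,z_l)$ is a
complete intersection ideal with zero set $D$, and $b$ is not a zero divisor
modulo $J_P$. If $\kappa=1$, then $J_P$ is the ideal of $D$. By condition (3)
there is therefore an ideal sheaf $J$ on $Y$, with stalks $J_P$ at the special
points, whose zero set is the union of the auxiliary curves.

Let $I_i$ be the ideal sheaf of the functions which vanish on $R$ and whose germ
at each special point lies in $(bz_{i-1},b^2)$. The zero set of $I_i+J$ consists
of the special points, so $\sigma_i^q\in I_i+J$ for large $q$. By Serre
vanishing there are then global sections $s_i$, of the same multiple of $A$ as
$\sigma_i^q$, with
$$s_i\in J,\qquad s_i-\sigma_i^q\in I_i .$$
We take $q$ large and the $s_i$ general with these properties. They may be
changed by any section of $I_i\cap J$, and this ideal contains $bz_{i-1}$ at
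$P$. Hence at each special point
\begin{equation}\label{triangular}
s_i\equiv z_i^{\,q'}+({\rm unit})\,b\,z_{i-1}\pmod{b^2},\qquad q'=q\,q_P/q_0 .
\end{equation}

Let $S$ be the common zero set of the $s_i$. It contains the auxiliary curves,
and $S\cap R=\Gamma$. Outside $R$ and the auxiliary curves, the $s_i$ move in
very ample systems. So $S$ is an irreducible surface whose class is a multiple
of $A^{d-2}$, and $S\cap Z_j$ is an irreducible curve for every $j$. In
particular $M\cdot\Gamma_a=0$ for all $a$, while $M$ has positive degree on the
other curves $S\cap Z_j$.

\medskip\noindent\emph{Step 3: near $P$, the curve $D$ is the zero set of one
function on $S$.} This is the purpose of the triangular form
(\ref{triangular}); the use of $p$-th powers is suggested by \cite{CN}. We
construct $z'_l,\dots,z'_0\in J_P$ with $z'_i\equiv w_iz_i$ modulo $b$, for
units $w_i$. Put $z'_l=z_l$. Given $z'_i$ with $i\ge1$, define $z'_{i-1}$ by
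$$s_i=(z'_i/w_i)^{q'}+b\,z'_{i-1}.$$
By (\ref{triangular}) this is possible, and $z'_{i-1}$ is a unit times $z_{i-1}$
modulo $b$. It lies in $J_P$ because $b$ is not a zero divisor modulo $J_P$.

Now $z'_i-w_iz_i\in J_P\cap(b)=bJ_P$. So the $z'_i$ generate $J_P$ by Nakayama's
lemma. On $S$, the vanishing of $z'_0$ forces in turn that of
$z'_1,\dots,z'_l$. Hence $S\cap\{z'_0=0\}=D$ near $P$. The same equations show
that $J_P\O_S$ is generated by $z'_l$ at the generic point of $D$. So $S$ is
regular at that point if $D$ is transversal to $R$.

\medskip\noindent\emph{Step 4: a nef and big divisor.} Let $\tilde S$ be
obtained by normalizing $S$ and resolving the singular points which do not lie
over $\Gamma$. For each auxiliary curve $D$ there is a $\Q$-Cartier divisor
$\tilde D$ on $\tilde S$, supported over $D$, which pushes forward to the cycle
$D$ and is a rational multiple of ${\rm div}(z'_0)$ near each special point of
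$D$. If $D$ is transversal to $R$, take its strict transform. Otherwise $D$ has
only one special point, and we take a multiple of the closure of the local
divisor of $z'_0$.

Near $\Gamma$ the divisor $\tilde D$ comes from $S$, so it can be restricted to
$\Gamma$. If $R_a\cdot S=m_a\Gamma_a$, its degree on $\Gamma_a$ is
$(D\cdot R_a)/m_a$. Put
$${\cal D}=\sum_{a,j}\big(\tilde D^+_{a,j}-\tilde D^-_{a,j}\big).$$
Then ${\cal D}$ has degree zero on each $\Gamma_a$, and its push-forward to $Y$
is numerically trivial.

Choose a small effective $\Q$-divisor $\Delta$, exceptional for the resolution,
such that $A'-\Delta$ is ample on $\tilde S$. Fix a rational $\delta>0$ so small
that $A'-\Delta+\delta{\cal D}$ is ample, and put
$$M'=M-\Delta+\delta{\cal D}\ \sim_\Q\
(A'-\Delta+\delta{\cal D})+\sum b_jZ_j|_{\tilde S}.$$
This divisor is big. It has degree zero on the curves over $\Gamma$. It has
positive degree on the exceptional curves and on all curves outside the $Z_j$.
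If $\Delta$ and $\delta$ are small enough, it has positive degree on the
finitely many remaining curves, since $M$ does. So $M'$ is nef and big, and its
null locus is the preimage of $\Gamma$. Its push-forward to $Y$ is a positive
multiple of $\gamma$.

\medskip\noindent\emph{Step 5: specialization.} Spread out the construction
over a tower of surjective morphisms of $k$-varieties
$\Omega_s\to\dots\to\Omega_1\to\Omega_0={\rm Spec}\,k$. Here $\Gamma_a$ is defined
over $\Omega_{a-1}$, the curves of type $a$ are defined over $\Omega_a$, and
$\tilde S$ and $M'$ are defined over $\Omega_s$. After shrinking, the
conclusions of Step 4 hold at every point of $\Omega_s$, with the same $\delta$.
We may also assume that every fibre of $\Omega_a\to\Omega_{a-1}$ dominates the
corresponding $\Gamma_a^{2g}$ through the initial points.

We choose compatible $k$-points of $\Omega_1,\dots,\Omega_s$ so that $M'$ is
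zero in $\Pic(\Gamma_{\le a})_\Q$ for each $a$. This condition involves only the
curves of type at most $a$, by condition (1). Suppose that the point of
$\Omega_{a-1}$ has been chosen. Let ${\cal J}\subset\Pic\Gamma_{\le a}$ be the
group of line bundles which are trivial on $\Gamma_{\le a-1}$ and have degree
zero on $\Gamma_a$. It is a connected group variety, generated by the
differences of points of $\Gamma_a$ which are smooth on $\Gamma_{\le a}$. On
$\Gamma_{\le a}$ we have
$$M'=\xi+\delta'\sum_{j=1}^g\big(x^+_{a,j}-x^-_{a,j}\big),$$
where $\xi\in{\cal J}(k)\otimes\Q$ is already determined and $\delta'$ is a fixed
positive rational number.

Since $g>\dim{\cal J}$, the sum takes all values in a dense open subset of
${\cal J}$. In characteristic $p$, the torsion subgroup of ${\cal J}(k)$ is Zariski
dense and the quotient by it is divisible. So the solutions $y$ of
$\xi+\delta'y=0$ in ${\cal J}(k)\otimes\Q$ form a dense subset of ${\cal J}(k)$.
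Hence a suitable point of $\Omega_a$ exists.

We have obtained a projective surface $\tilde S$ over $k$ with a nef and big
divisor $M'$ which is torsion on its reduced null locus. In characteristic $p$
such a divisor is semiample, by Keel's theorem \cite[Theorem 0.2]{Ke}. A general
member of a large multiple of $M'$ is an irreducible curve which misses the null
locus. Its image in $Y$ is the required curve. \qed

\section{Proofs of the main theorems}

\head{Complete curves in $E/N$}

\begin{proposition}\label{inW}
Let $G$ be semisimple of adjoint type and let $E$ be a $G$-bundle on a big open
set $U$ which satisfies (\ref{gapeq}). Then every finite subset $\Sigma$ of
$W=E/N$ lies on a complete integral curve in $W$ whose map to $X$ is of class
$\alpha$.
\end{proposition}
\proof
If $G$ is trivial and $n=2$, then $\alpha$ is ample and the claim is clear.
Otherwise $\dim W\ge3$. Let $\beta_1,\dots,\beta_r$ be the simple roots. Then
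$W$ is the fibre product over $\Phi$ of the complements of the zero sections in
the $L_{\beta_i}$. Let $W^+$ be the corresponding $(\P^1)^r$-bundle over $\Phi$,
with zero divisors $O_i$ and divisors at infinity $O_i^\infty$. It is smooth
and projective over $U$, with rational fibres.

Blow up $\Sigma$, with exceptional divisors $e_x$. Extend $\gamma$ to the
blow-up $W'$ of $W$ by putting $\gamma(e_x)=\epsilon$ for a small rational
$\epsilon>0$. Since $\mult_xZ\le\deg Z$, the conclusion of Corollary \ref{polar}
holds on $W'$. Let $Y_0$ be a normal projective compactification of the blow-up
of $W^+$ in which the complement of $W'$ supports a Cartier divisor. Define
$\gamma$ on $Y_0$ by restriction to $W'$, and take $Y$ from Proposition
\ref{lefschetz}.

Then $Y\setminus R$ maps to $W'$. A curve as in Theorem \ref{curves} is of class
$\alpha$, and it meets every $e_x$ because $\gamma(e_x)>0$. So it suffices to
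order the components of $R$ and show that they are accessible.

There is a closed set $Z\subset W^+$ of codimension at least two such that
$Y^\circ=W^+\setminus Z$ is an open subset of $Y$ and $R\cap Y^\circ$ is smooth.
We list first the components of $R$ which do not meet $Y^\circ$, then the
$O_i^\infty$, and last the $O_i$.

\medskip\noindent\emph{The divisors $O_i^\infty$.} A general fibre of the $i$-th
$\P^1$-fibration misses $Z$. It meets $R$ transversally in one point of
$O_i^\infty$ and one point of $O_i$. Distinct fibres are disjoint, so
$O_i^\infty$ is accessible.

\medskip\noindent\emph{The divisors $O_i$.} Since $G$ is semisimple, a positive
multiple of the $i$-th fundamental coweight is a sum of simple coroots.
Smoothing a tree of lines gives a generically immersive map $\P^1\to G/B$ on
which $L_{\beta_i}$ has positive degree and the other $L_{\beta_j}$ have degree
zero. Lift it to the fibre of $W^+$ by nowhere vanishing sections of the
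$L_{\beta_j}$, $j\ne i$, and by a section of $L_{\beta_i}$ which vanishes at a
single general point. The image meets the boundary only at that point, and it
is smooth there.

The group $G\times T$ acts transitively on $G/N$ and on the open stratum of the
fibre of $O_i$. So a general translate of this curve, in a general fibre over
$U$, misses $Z$. The initial points of these translates fill a dense open subset
of $O_i$. Hence $O_i$ is accessible.

\medskip\noindent\emph{The other components.} Let $x\in R_a$ be a smooth point
of $Y$ and of $R$, over any algebraically closed field $k'\supset k$. Choose a
formal arc in $Y$ which is transversal to $R_a$ at $x$ and whose generic point
lies in $Y^\circ$. The set of such arcs is open in $Y^\circ(k'((t)))$ for the
$t$-adic topology. Its image in $X(k'((t)))$ is open, because $Y^\circ\to X$ is
smooth.

Let $C\subset X\times\P^1$ be a general complete intersection curve of large
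degree containing a high order jet of the graph of the projected arc, at a point
$P\in C$. Since $X$ is smooth, so is $C$. Also $C\setminus P$ maps into $U$, and
the preimage of $Z$ in the pull-back of $W^+$ to $C\setminus P$ has codimension
at least two. The bundle $E$ is trivial over $k'(C)$, by the theorem of
Steinberg and Borel--Springer. So the pull-back of $W^+$ extends to a smooth
projective family over $C$ whose generic fibre is rational. By weak
approximation it has a section whose image in $Y$ passes through $x$ at $P$,
transversally to $R_a$.

Attach many very free rational curves in general fibres, and smooth the
resulting comb while keeping a high order jet at $P$ fixed (\cite[IV.6.10]{Ko},
\cite[\S2]{GHS}). This gives a section with the same jet, of order $j$ say,
whose normal bundle ${\cal N}$ satisfies
$$H^1\big(C,{\cal N}(-(j+1)P-y-y')\big)=0\quad\mbox{for all }y,y'\in C.$$
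Consider a general deformation with this jet. By a count of dimensions, on
$C\setminus P$ it misses $Z$ and any given finite set, and it is transversal to
the $O_i$ and the $O_i^\infty$. It is also injective there, unless $G$ is
trivial, in which case there are no such divisors. So its image is a transversal
curve of type $a$ with initial point $x$. Taking for $x$ the geometric generic
point of a curve $\Gamma\subset R_a$ and spreading out, we see that $R_a$ is
accessible. \qed

\head{Proof of Theorems \ref{main}, \ref{hol} and \ref{restr}}

We use two standard facts about a smooth projective curve $C$ in characteristic
$p$. First, a reduction of a bundle to a subgroup scheme lifts, on a finite
cover of $C$, to the reduced identity component. Secondly, a bundle under a
connected unipotent group becomes trivial on a finite cover, because
$H^1(C,\O_C)$ is killed by Frobenius and Artin--Schreier covers.

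Let $E$ be absolutely semistable. By Proposition \ref{reduction} we may replace
$X$ by a finite cover and $E$ by a $G'$-bundle with full holonomy on a big open
set $U$. Curves of the pulled-back class on the cover give curves of class
$\alpha$ on $X$. Write the adjoint group of $G'/{\rm Rad}(G')$ as
$G_1\times G_2$, where $G_2$ is the product of the flat simple factors. By
Proposition \ref{gap}, the $G_1$-bundle $E_1$ obtained from $E$ satisfies
(\ref{gapeq}). By specialization of sections, this remains true over every
algebraically closed $k'\supset k$. Proposition \ref{inW} and the second fact
above give the following statement.

\begin{quote}
$(*)$ Every finite subset of $U(k')$ lies in the image of a curve
$f:C\to U_{k'}$ of class $\alpha$ such that $f^*E_1$ is trivial.
\end{quote}

Apply $(*)$ to the $m$ tautological points over $k'=\overline{k(X^m)}$. The
curve obtained, or any finite cover of it, then spreads out with its
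trivialization to an $m$-connecting family.

\medskip
In Theorem \ref{hol} we have $G'=G$, and no cover of $X$ is needed. If
${\rm ad}(E)$ is not numerically flat, then $G_1$ is the adjoint group of $G$.
So $f^*E$ is trivial on a finite cover of $C$, as required.

\medskip
For Theorem \ref{restr}, let $f:C\to U$ be any member of such a family. The
$G_1$-bundle on $C$ is trivial, and the $G_2$-bundle is strongly semistable
because its factors are flat. So the extension of $f^*E$ to the reductive
quotient of $G'$ is strongly semistable. By \cite[Theorem 3.23]{RR}, the bundle
$f^*E(V)$ is semistable for each irreducible representation $V$ of $G'$. It has
degree zero, since $f$ is of class $\alpha$. Hence $f^*E(V)$ is semistable for
every representation of $G$, and $f^*E$ is strongly semistable.

\medskip
Finally we prove Theorem \ref{main}, with $\alpha=H^{n-1}$. Assume (1). The
hypothesis implies that $X$ is simply connected. So the cover in Proposition
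\ref{reduction} is a Frobenius morphism, and its source satisfies the same
hypotheses as $X$.

Suppose that $E(V)$ is numerically flat for a representation $V$ of $G'$. Then
$E(V)$ is trivial. For each of its sections $s$, full holonomy applied to the
section $(s,1)$ of $E(V\oplus k)$ shows that $s$ is given by a $G'$-invariant
vector. So $V$ is a trivial representation. In particular $G_2$ is trivial.

A character of $G'$ gives a line bundle of degree zero. It is numerically flat,
because the Picard number is one. So $G'$ has no non-trivial characters, and its
radical is unipotent. The kernel of $G'\to G_1$ therefore has unipotent reduced
identity component. By the two facts above, $f^*E$ is trivial on a finite cover
of each curve in $(*)$. This proves (2) and (3).

Clearly (3) implies (4). Assume (2) or (4). A non-zero section of $E(V)\otimes L$
remains non-zero on one of the curves, so $L$ has non-negative degree on that
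curve. As the Picard number is one, $L\cdot H^{n-1}\ge0$. This proves (1). \qed

\section{Splitting of arbitrary bundles}

On $\P^1$, every principal bundle with reductive structure group is induced from
a line bundle. We show that the same holds on suitable curves in $X$.

\begin{corollary}\label{split}
Let $X$ be as in Theorem \ref{main}, let $G$ be connected reductive and let $E$
be any rational $G$-bundle. For every $m$ there is an $m$-connecting family of
curves on whose members $E$ is induced from a line bundle by a one-parameter
subgroup of $G$. In particular, every vector bundle on $X$ restricts on such a
family to a direct sum of powers of a single line bundle.
\end{corollary}
\proof
By \cite[Theorem 5.1]{L1}, a Frobenius pull-back of $E$ has a reduction to a
parabolic subgroup $P$ with the following properties. The associated bundle
under the Levi quotient $L$ is strongly semistable, and the graded pieces of the
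unipotent radical give vector bundles of positive degree.

Apply Theorem \ref{main} to the adjoint group of $L$, and let $f:C\to X$ be the
geometric generic member of the resulting family. On a finite cover of $C$, the
$L$-bundle reduces to the central torus $Z$ of $L$. The characters of $L$ span
${\cal X}^*(Z)_\Q$, and $\Pic(X)_\Q=\Q H$. So on a further cover the $Z$-bundle is
induced by a one-parameter subgroup from a root of $f^*\O(H)$. The unipotent
radical is then filtered by line bundles of positive degree, and every class in
$H^1$ of such a bundle is killed by a power of Frobenius. So the $P$-bundle
reduces to $Z$ on a finite cover. It remains to spread out this cover. \qed

\rem\label{sharp}
Both hypotheses of Theorem \ref{main} are needed. On an abelian surface of Picard
number one, let $L\in\Pic^0$ have infinite order. The surface is simple, so $L$
has infinite order on every curve. Thus $L\oplus L^{-1}$ is a strongly semistable
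${\rm SL}_2$-bundle which is trivial on no curve.

Next let $x,y$ be points of a K3 surface such that $x-y\ne0$ in
${\rm CH}_0\otimes\Q$. Such points exist if the Picard number is less than $22$
and $k$ is large enough \cite[Appendix to Lecture 1]{Bl}. Let $X$ be the blow-up
at $x$ and $y$, with $H=H_0-e_x-e_y$ for a sufficiently ample $H_0$, and let
$L=\O(e_x-e_y)$. Numerically flat bundles on $X$ are trivial, and $L\oplus L^{-1}$
is strongly semistable. If it were trivial on a curve of class $H$, then
$c_1(L)\cdot H=x-y$ would vanish in ${\rm CH}_0(X)_\Q$. So for a torus the
obstruction treated in Section 5 can be non-zero.

\end{document}
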